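\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\MM}{\mathbb M}
\newcommand{\kk}{\Bbbk}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ff}{\mathfrak f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
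\numberwithin{equation}{section}

\begin{document}

\title{Kobayashi hyperbolicity of adjoint linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an ample divisor on a smooth complex projective $n$-fold $X$. We prove that almost every member of $|K_X+mL|$ is Kobayashi hyperbolic for $m\ge n^4$. This is an analytic form of a conjecture of Moraga and Yeong, with a polynomial bound. For very ample $L$ we obtain their conjectured bound $m\geq 3n+1$. The first result follows from a theorem on arbitrary embedded $n$-folds: if every curve spans a linear space of dimension at least $n^3$, then almost every hyperplane section is Kobayashi hyperbolic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Brody's theorem \cite{Br78}, a projective variety is Kobayashi hyperbolic exactly when it contains no nonconstant entire curve. Such a variety is algebraically hyperbolic \cite{De97}. The converse is open, because an entire curve need not lie in an algebraic curve. For hypersurfaces, the two properties have mostly been studied by different methods. Clemens, Ein and Voisin \cite{Cl86,Ei88,Vo96} bound the genus of a curve by deforming it together with the hypersurface. Siu and Brotbek \cite{Si15,Br17} exclude entire curves with jet differentials, for general members of a high multiple of a very ample divisor. Moraga and Yeong proposed a statement that is uniform over all polarized manifolds.

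\begin{conjecture}[\cite{MY}]\label{conj}
If $L$ is ample on a smooth projective variety $X$ of dimension $n\ge2$, then a very general member of $|K_X+(3n+1)L|$ is algebraically hyperbolic.
\end{conjecture}

They proved this for toric varieties. Later work treats spherical varieties with smooth orbit closures \cite{KS}, varieties with positive tangent bundle \cite{IMRY} and abelian varieties \cite{Ca}. On the analytic side, Guo, Hou and Xie \cite{GHX1} recently showed that almost every hypersurface of degree $d\ge 2n-2$ in $\PP^n$ is Kobayashi hyperbolic when $n$ is large. They also showed that entire curves on surfaces of general type are algebraically degenerate \cite{GHX2}.

We prove Kobayashi hyperbolicity of adjoint divisors with no assumption on $X$ or $L$. Here ``almost every'' refers to Lebesgue measure.

\begin{theorem}\label{thm:ample}
Let $L$ be an ample divisor on a smooth projective variety $X$ of dimension $n\ge2$. If $m\ge n^4$, then almost every member of $|K_X+mL|$ is Kobayashi hyperbolic.
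\end{theorem}

\begin{theorem}\label{thm:va}
If moreover $L$ is very ample, then the same holds for $m\ge 3n+1$.
\end{theorem}

Hyperbolicity is open in the Euclidean topology. The hyperbolic members therefore form a dense open set of full measure, and some are defined over $\overline{\mathbb Q}$ if $X$ and $L$ are. We do not reach the bound $3n+1$ for arbitrary ample $L$, and we do not show that this open set is Zariski open.

The divisor $K_X+mL$ need not be a multiple of another divisor, and its very ampleness is a conjecture of Fujita. Theorem~\ref{thm:ample} comes from the following statement, which needs only separation of points.

\begin{theorem}\label{thm:span}
Let $X\subset\PP^N$ be an irreducible, possibly singular, projective variety of dimension $n\ge2$. Suppose that
\begin{enumerate}
\item every curve in $X$ spans a linear space of dimension at least $n-1$, and
\item every rational curve in $X$ spans one of dimension at least $(n-1)(n^2+1)$.
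\end{enumerate}
Then almost every hyperplane section of $X$ is Kobayashi hyperbolic.
\end{theorem}

The main step, Theorem~\ref{thm:criterion}, says that for almost every equation an entire curve behaves numerically as if it deformed with the equation. We attach to the curve a differential field with a degree function. Using jet differentials, we show that the differential forms of positive slope are conormal to algebraic foliations. The obstruction to deforming the curve thus lives on a finite-dimensional space of leaves. We approximate the leaves by varieties of polynomially bounded degree, and a quantitative Sard lemma then removes the obstruction for almost every equation. In Section~\ref{sec:adjoint}, the resulting deformations produce a curve of small span.

The closest earlier work is \cite{GHX1}. It also varies the equation without varying the entire curve, and it estimates the height of the subspace that appears in Lemma~\ref{lem:Lambda}. Its deformations come from polynomial discs in $\PP^n$, and its lower bound comes from powers of linear forms. Neither is available for a general adjoint system. Our degree functions are a form of the globally valued fields of Ben Yaacov and Hrushovski \cite{BDHS}. Other borrowed ideas are credited where they are used.

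\section{Preliminaries}

This section sets up slopes over a field with a degree function and gives a criterion for producing rational curves.

\begin{notation}
We fix an irreducible variety $X\subset\PP^N$ of dimension $n\geq 2$ and put $E=\cO_X(1)$. Let $V$ be the space of linear forms on $\PP^N$, and let $Y_t\subset X$ be the zero locus of $t\in V$. Let $\kk\subset\CC$ be a countable algebraically closed field over which $X$, and $L$ if present, are defined. Derivations and differentials are taken over $\kk$.
\end{notation}

\begin{definition}
A \emph{model} of a countable field $F\supset\kk$ is a smooth projective $\kk$-variety $W$ with an embedding $\kk(W)\subset F$. We write $W'\ge W$ if $\kk(W)\subset\kk(W')$ and the map $W'\to W$ is a morphism. A \emph{degree function} is a system of homomorphisms $\deg\colon\operatorname{Pic}W\to\mathbb R$, compatible with pullback and nonnegative on effective divisors. It is then nonnegative on pseudoeffective divisors. The \emph{height} of a point of $\PP^M(F)$ is the degree of the pullback of $\cO(1)$, and the height of $g\in F$ is that of $(1:g)$.

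An open subset of a model is \emph{full} if its complement lies in an effective divisor of degree zero. A \emph{bundle} is a vector bundle on a full open set, identified with its pullbacks and restrictions. Its determinant has a well-defined degree, and its generic fiber gives an $F$-vector space. A \emph{morphism} is a linear map of these spaces that is regular on some full open set.
\end{definition}

The words injective and surjective refer to the $F$-vector spaces. Every subspace becomes a subbundle on a higher model, and we always give it this structure. A bijective morphism does not decrease the degree, and it is an isomorphism if the degrees agree.

\begin{lemma}\label{lem:HN}
Every bundle $\cE$ has a Harder--Narasimhan filtration, with pieces $\cE^{\ge a}$ and $\cE^{>a}$ preserved by morphisms. Both $\mu_{\max}$ and $\mu_{\min}$ are additive on tensor products.
\end{lemma}

\begin{proof}
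We follow \cite[\S4.3]{CM}. Subbundles satisfy $\deg(A+B)+\deg(A\cap B)\ge\deg A+\deg B$, so it suffices to see that the maximal slope is attained. If $\cE$ is not semistable, take $A$ of maximal rank with $\mu(A)>\mu(\cE)$. The inequality gives $\mu(B)\le\mu_{\max}(A)$ for all $B$, and we use induction on the rank.

On each model, $\deg$ is a movable curve class. The number $\mu_{\max}(\cE)$ is the increasing limit of the maximal slopes for these classes. Additivity therefore follows from additivity for movable classes \cite[\S4]{GKP}.
\end{proof}

\begin{construction}
The space $\Omega_F$ is the directed union of the spaces $\Omega_W$. Put $\Omega^{>a}=\bigcup_W\Omega_W^{>a}$. For $a\ge0$ put
\[
\fg^a=(\Omega^{>-a})^\perp=\{\xi\in\Der F:\ \xi|_{\kk(W)}\in T_W^{\ge a}\text{ for all }W\}.
\]
For a subspace $\mathfrak a\subset\Der F$, let $\mathfrak a_W$ be its image in $T_W$.
\end{construction}

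Suppose that $\mathfrak a_W\subset A\subset T_W$, where $A$ is a subbundle on $W'\ge W$. A local section $\omega$ of $A^\perp$ is a regular form on $W'$, and $\omega([\xi,\eta])=-d\omega(\xi,\eta)$ for $\xi,\eta\in\mathfrak a$. So the bracket induces a morphism
\begin{equation}\label{eq:bracket}
\textstyle\bigwedge^2\mathfrak a_{W'}\longrightarrow T_W/A.
\end{equation}

\begin{lemma}\label{lem:Lie}
The space $\fg^a$ is a Lie algebra, and $\mu_{\min}(\fg^a_W)\ge a$ for every $W$.
\end{lemma}

\begin{proof}
For high $W'$ we have $\Omega^{>-a}\cap\Omega_W=\Omega_{W'}^{>-a}\cap\Omega_W$. Hence $\fg^a_W$ is the image of $T_{W'}^{\ge a}$, which gives the inequality. For $A=T_W^{\ge a}$, the morphism \eqref{eq:bracket} vanishes because $2a\ge a$.
\end{proof}

The next proposition adapts the algebraicity and uniruledness criteria of Bost, Bogomolov--McQuillan and Campana--P\u aun \cite{Bo01,BM,CP}.

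\begin{proposition}\label{prop:rational}
Let $x\in X(F)$, and let $\fg\subset\Der F$ be an $F$-subspace closed under brackets. Let $\fk\subset\fg$ consist of the derivations killing $\kk(x)$, and let $F_0$ be the subfield killed by $\fk$. Put $q=\inf\deg\fg_W$, taken over the models $W$ of $F_0$ on which $x$ is a morphism.

Let $H$ be nef on such a model $W_0$, and let $\tau\ge0$ be rational with $\tau\deg H<q$. Then some model $W\ge W_0$ of $F_0$ has a fibration whose general fiber $\Phi$ has positive dimension and satisfies:
\begin{enumerate}
\item the map $\Phi\to X$ is generically finite onto its image;
\item the functions in $\kk(W)$ killed by $\fg$ are constant on $\Phi$;
\item $K_\Phi+\tau H$ is not pseudoeffective.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $x_1,\dots,x_e\in\kk(x)$ and a basis $\partial_1,\dots,\partial_e$ of $\fg$ modulo $\fk$ with $\partial_ix_j=\delta_{ij}$. The brackets $[\partial_i,\partial_j]$ and $[\fk,\partial_i]$ kill $x_1,\dots,x_e$, so they lie in $\fk$. Hence the $\partial_i$ preserve $F_0$ and commute there. They span a Lie algebra $\mathfrak h\subset\Der F_0$, faithful on $\kk(x)$, with $\deg\mathfrak h_W=\deg\fg_W$. From now on we work over $F_0$.

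Fix $\mu>0$ with $\tau\deg H<q-e\mu$. The subspaces $\mathfrak h_W^{\ge\mu}\subset\mathfrak h$ decrease as $W$ grows. After enlarging $W_0$, they equal a fixed $\ff$ for all $W\ge W_0$. Then $\deg\ff_W\ge q-e\mu>0$, and $\ff$ is closed under brackets by \eqref{eq:bracket}. Let $d$ be its rank, and let $\partial_1,\dots,\partial_d$ now denote a commuting basis of $\ff$.

\emph{Step 1: the leaves are algebraic.} Let $A$ be very ample on $W_0$. Regard a basis $(s_i)$ of $H^0(mA)$ as rational functions, and filter the trivial bundle $I^0=H^0(mA)\otimes F_0$ by
\[
\textstyle I^j=\{\sum a_i\otimes s_i:\ \sum a_i\partial^\beta s_i=0\text{ for }|\beta|<j\}.
\]
We have $I^0/I^1=\cO(mA)$. Differentiating the coefficients $a_i$ gives injective morphisms $I^j/I^{j+1}\to\ff_{W'}^\vee\otimes I^{j-1}/I^j$, for any $W'$ on which all $I^j$ are subbundles. Thus $\mu_{\max}(I^j/I^{j+1})\le m\deg A-j\mu$. Since $\deg(I^0/I^\infty)\ge0$, the mean of $j$, weighted by rank, is $O(m)$. So at least half of the rank of $I^0/I^\infty$ occurs in orders $j=O(m)$, and this rank is $O(m^d)$.

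The spaces $I^\infty$ therefore define a subscheme of $W_0\otimes F_0$ of dimension at most $d$ through the tautological point. They are stable under differentiation of the coefficients, so this subscheme is defined over a finitely generated field killed by $\ff$. After adjoining that field to $\kk(W_0)$, we find that $\ff$ is the relative tangent space of a fibration $W\to B$. This gives (1) and (2).

\emph{Step 2: the canonical class.} By \cite[Theorem 2.1]{AK} we may assume that $(W,\Delta)\to(B,\Delta_B)$ is a toroidal morphism of simple normal crossing pairs. Let $\cF\subset T_W$ be the saturated foliation, $\cF^{\log}$ the relative logarithmic tangent bundle, and $\Delta^h$ the horizontal part of $\Delta$. The vertical components of $\Delta$ are invariant and the horizontal ones are not. Hence $c_1(\cF^{\log})=-K_\cF-\Delta^h$.

Fix $\epsilon>0$. On a blow-up $(W',\Delta')$ along strata, call a component \emph{short} if its multiplicity in the pullback of $\Delta$ is less than $1/\epsilon$. We can make the short components disjoint, by repeatedly blowing up the intersection of two of them with least sum of multiplicities. Let $\Gamma$ be the sum of the components of $\Delta'$ that are horizontal or not short. Then $\deg\Gamma\le\deg\Delta^h+\epsilon\deg\Delta$.

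The pullback of $\cF^{\log}$ is a subbundle of $T_{W'}(-\log\Delta')$. At most one short vertical component $\{w_1=0\}$ passes through a given point, and $w_1\partial/\partial w_1$ has nonzero image in $T_B(-\log\Delta_B)$ there. So some maximal minor of $\cF^{\log}\to T_{W'}(-\log\Delta')$ that omits the $w_1$-row is a unit. It follows that the ideal of maximal minors of $\cF^{\log}\to T_{W'}$ contains $\cO(-\Gamma)$. Therefore
\[
q-e\mu\le\deg\ff_{W'}\le\deg\cF^{\log}+\deg\Gamma\le-\deg K_\cF+\epsilon\deg\Delta .
\]
Letting $\epsilon\to0$, we get $\deg(K_\cF+\tau H)<0$.

By \cite[Proposition 4.1]{Dr}, if $G$ is an effective $\mathbb Q$-divisor with $(\Phi,G|_\Phi)$ log canonical and $\kappa(K_\Phi+G|_\Phi)\ge0$, then $K_\cF+G$ is pseudoeffective. If (3) failed, we could apply this to a general $G$ equivalent to $\tau H$ plus a small ample divisor. That would give $\deg(K_\cF+\tau H)\ge0$.
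\end{proof}

By \cite{BDPP}, condition (3) gives a movable curve on which $K_\Phi+\tau H$ is negative. By \cite{MM}, $\Phi$ is then covered by rational curves $R$, and for $\tau>0$ we may take
\begin{equation}\label{eq:MM}
H\cdot R\le 2n/\tau .
\end{equation}

\section{Hyperbolicity of hyperplane sections}

The goal of this section is to reduce hyperbolicity almost everywhere to an algebraic condition. Subsection~\ref{ss:field} builds a field from an entire curve. Subsection~\ref{ss:sard} produces deformations transverse to a foliation, and Subsection~\ref{ss:jets} supplies the foliation.

\begin{definition}\label{def:moving}
A \emph{moving point} of $X$ consists of a field $F$ with a degree function, points $x\in X(F)$ and $t\in V\otimes F$, and a derivation $D\in\fg^0$, such that:
\begin{enumerate}
\item $t(x)=0$, $Dt=0$, and the coordinates of $t$ have height zero;
\item $Dx\neq0$ and $\deg E>0$, where $E$ is pulled back by $x$;
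\item the map $\fg^0\to V\otimes F$, $\xi\mapsto\xi t$, is surjective.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:criterion}
If $X$ has no moving point, then $Y_t$ is Kobayashi hyperbolic for almost every $t\in V$.
\end{theorem}

\subsection{The field of an entire curve}\label{ss:field}

Fix $t$ such that $Y_t$ is not hyperbolic. Our deformations will satisfy their equations only approximately, so we need a field in which very small errors vanish. We adapt Robinson's construction of asymptotic numbers.

We work in an ultrapower over a nonprincipal ultrafilter on $\mathbb N$, and use transfer and countable saturation. Functions are internal. The constants $a,b,c,C$, and those implied by $O(\cdot)$, are standard. Write $A\prec B$ if $A^a<B$ for all $a\in\mathbb N$. Let $\DD_r$ be the disc of radius $r$.

\begin{lemma}\label{lem:disc}
There are an internal entire curve $\varphi$ in $Y_t$, with Ahlfors--Shimizu characteristic $T(r)$, and an infinite number $R=e^\lambda$ such that $T(2)$ is finite, $\lambda\prec T(R)$, and for $1\le r\le R$,
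\[
T(2r)\le(T(r)+\lambda)^C,\qquad \sup\nolimits_{\DD_r}\|\varphi'\|\le e^{CT(r)+C}.
\]
\end{lemma}

\begin{proof}
Take a nonconstant entire curve $f$ with $\|f'\|\le1$. Let $\mu$ be its area measure and $A(r)=\mu(\DD_r)=O(r^2)$. If $A(r)$ is bounded by a power of $\log r$, then $\varphi=f\circ\exp$ satisfies $cr\le T(r)\le r^C$ for large $r$, and any infinite $R$ works.

Otherwise there is an infinite $\rho$ with $\log\rho\prec A(\rho)$. Since $A(r)=O(r^2)$, after multiplying $\rho$ by $4$ at most $O(\log\rho)$ times we also have $A(4\rho)\le32A(\rho)$. For fixed $r\le\rho$, consider the points $z\in\DD_\rho$ with
\[
\mu(z+\DD_{2r})>(\log\rho)^2\mu(z+\DD_r).
\]
A maximal $r$-separated subset shows that they have measure $O(A(4\rho)/(\log\rho)^2)$. So some $z_0\in\DD_\rho$ avoids these sets for all $r=2^{-i}\rho\ge1/2$. Take $\varphi(z)=f(z_0+z)$ and $R=\rho/2$.
\end{proof}

Call $r\le R$ \emph{outer} if $\lambda\prec T(r)$. Half of an outer radius is outer. A statement holds for \emph{small outer} $r$ if it holds for all outer $r$ below some outer radius. By saturation, countably many such statements hold simultaneously. If $\lambda\prec\Theta$, then $T(r)\prec\Theta$ for small outer $r$. An inequality holds \emph{off small discs} if it holds on a disc of outer radius, outside a union of discs of total radius $e^{-\Theta}$ with $\lambda\prec\Theta$.

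For a meromorphic function $g$, let $-v(g)$ be the mean of $\log|g|$ on the unit circle. Let $T(r,g)$ be its Nevanlinna characteristic, with poles weighted by $w_r(z)=\log^+(r/\max(1,|z|))$. Jensen's formula reads $T(r,1/g)=T(r,g)+v(g)$. On $\DD_r$ we can write $g=g_1/g_0$, where the $g_i$ are holomorphic, $|g_i|\le1$, $g_0$ vanishes only at the poles of $g$, and $v(g_0)=T(r,g)$.

If $G$ is holomorphic on $\DD_r$ with $|G|\le1$, then it has $O(v(G))$ zeros in $\DD_{3r/4}$. The Poisson--Jensen formula gives, on $\DD_{r/2}$,
\begin{equation}\label{eq:PJ}
-Cv(G)\log(r/\delta)\le\log|G|\le-c\,v(G)/\log r,
\end{equation}
where the left inequality holds at distance at least $\delta\le 1$ from the zeros.

\begin{construction}
Let $\cA$ be the ring of meromorphic functions $g$, each defined on some disc of outer radius, with $T(r,g)=O(T(r))$ for small outer $r$. It is closed under $D=d/dz$ by the lemma on the logarithmic derivative.

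Call $g\in\cA$ \emph{negligible} if $\lambda\prec v(g)$. By \eqref{eq:PJ}, this means that $|g|\le e^{-\Theta}$ off small discs for some $\Theta\succ\lambda$. The negligible functions form an ideal, which is stable under $D$ by Cauchy's estimate. Every other element is a unit by Jensen's formula. The quotient $\MM$ is thus a differential field containing $\CC(z)$.

Number the coordinates so that $|\varphi_0(0)|$ is largest. The functions $\varphi_i/\varphi_0$ lie in $\cA$ and define a point $x\in Y_t(\MM)$.
\end{construction}

Part (2) of the next lemma is a version of McQuillan's tautological inequality \cite{McQ}.

\begin{lemma}\label{lem:degree}
Every countable differential subfield $F\subset\MM$ containing $\kk(z,t,x)$ has a degree function with the following properties.
\begin{enumerate}
\item The element $z$ and the coordinates of $t$ have height zero, $\deg E=1$, and $Dx\ne0$.
\item Whenever $D$ is nonzero on a model $W$, it spans a line of nonnegative degree in $T_W$. In particular $D\in\fg^0$.
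\item If $g\in F$ and $g_0,\dots,g_M\in F^\times$ have lifts with $|g|\le e^{C\lambda}\max|g_i|$ off small discs, then $(g:g_0:\dots:g_M)$ and $(g_0:\dots:g_M)$ have the same height.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a countable differential $\kk$-subalgebra $\cA_0\subset\cA$ that maps onto $F$ and contains $z$, the coordinates of $t$, and the $\varphi_i/\varphi_0$. Choose an outer $r$ with $T=T(r)$ an integer. Take it so small that the countably many estimates used below hold on $\DD_{4r}$, with exceptional discs of total radius less than $e^{-T^b}$ for every $b$. On this disc, each non-negligible $g\in\cA_0$ is a monic rational function with at most $T^a$ zeros and poles, times a unit of modulus between $e^{-T^a}$ and $e^{T^a}$. Here $a$ depends on $g$.

Take nested square grids of mesh $2^{-T^b}$, for $b\ge1$. By a measure count and saturation, we may translate them so that all these zeros and poles are at distance at least $4^{-T^b}$ from the lines of level $b$. Let $\ord_Q g$ be the number of zeros minus the number of poles in a square $Q$, and let $w_Q$ be the value of $w_r$ at its center. For a tuple $\mathbf g=(g_i)$ in $\cA_0$, with negligible entries discarded, let $h_b(\mathbf g)$ be the standard part of
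\[
\frac1T\Big(\int_{|z|=r}\log\max_i|g_i|\,\frac{d\theta}{2\pi}-\sum_{Q\text{ of level }b}w_Q\min_i\ord_Qg_i\Big).
\]
These numbers are bounded and increase with $b$. Their limit $h(\mathbf g)$ vanishes on a single function, does not decrease when entries are added, and is additive under Segre products.

\emph{Proof of (3) for $h$.} Fix $b$ and take $b'\gg b$. Obtain $\tilde g_i$ from $g_i$ by moving each zero and pole to the center $c_{Q'}$ of its square $Q'$ of level $b'$. Put
\[
\textstyle\Pi=\prod_{Q'}(z-c_{Q'})^{\min_i\ord_{Q'}g_i}.
\]
Then $\tilde g_i/\Pi$ is holomorphic and bounded by $e^{T^a}$ on $\DD_{2r}$. Here and below $a$ may grow, but is independent of $b'$. Outside discs of total radius $2^{-T^{b'}/2}$ covering all zeros and poles, we have $|g_i|\le2|\tilde g_i|$, and hence $|g/\Pi|\le e^{T^a}$.

Let $Q$ have level $b$ and $w_Q>0$. Let $R_Q$ be the monic rational function formed by the zeros and poles of $g/\Pi$ in $Q$. The remaining factor has modulus at least $e^{-T^a}$ on $Q$. So $|R_Q|\le e^{T^a}$ on $Q$ outside those discs. If $R_Q$ had degree $-j<0$, we would have
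\[
\oint_{\partial Q}(z-c_Q)^{j-1}R_Q\,dz=2\pi i.
\]
Shrinking the contour to the boundary of the small discs shows that this is impossible for large $b'$. Thus $\ord_Qg\ge\ord_Q\Pi$, and the same holds for each $g_i$.

On $|z|=r$, the function $\log^+(|g|/\max|g_i|)$ is $O(\lambda)$ outside the exceptional arcs and has mean square at most $T^a$. Its mean is therefore $o(T)$. We obtain $h_b(g,\mathbf g)\le h_{b'}(\mathbf g)$, so $h(g,\mathbf g)=h(\mathbf g)$.

\emph{The degree function.} By what we just proved, $h(\mathbf g)$ depends only on the $\kk$-span of $\mathbf g$ in $F$. For a divisor $A$ on a model, put
\[
\deg A=h(H^0(A+H))-h(H^0(H))
\]
with $H$ sufficiently ample. If $S\subset H^0(A)$ is base point free, then $S\cdot H^0(H)=H^0(A+H)$ for sufficiently ample $H$. With the properties of $h$ listed above, this shows that $\deg$ is a well-defined degree function whose height is $h$.

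\emph{Proof of (1).} The heights of $z$ and $t$ vanish because $\log r=o(T)$. By the derivative bound in Lemma~\ref{lem:disc}, the coordinates $\varphi_i$ with $\varphi_i/\varphi_0$ negligible are $o(\|\varphi\|)$ on all of $\DD_{2r}$. For the same reason, if $b$ is large, then on each square of level $b$ one of the other coordinates has no zero. Jensen's formula now gives $h(x)=1$. If $Dx=0$, then $\|\varphi'\|\le e^{-T}$ outside the exceptional discs. The derivative bound would then make $T(r)$ finite.

\emph{Proof of (2).} If $\mathbf g$ embeds $W$ in a projective space, the line spanned by $D$ has degree $2h(\mathbf g)-h(\mathbf g\wedge\mathbf g')$. The entries of $\tilde{\mathbf g}\wedge\tilde{\mathbf g}'$ are holomorphic multiples of $\Pi^2$. By Rouch\'e's theorem on $\partial Q$, for $b'\gg b$ every non-negligible entry of $\mathbf g\wedge\mathbf g'$ has $\ord_Q\ge2\ord_Q\Pi$. The lemma on the logarithmic derivative bounds the integral term, and we get $h_b(\mathbf g\wedge\mathbf g')\le2h_{b'}(\mathbf g)$.
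\end{proof}

\subsection{A Sard lemma for leaves}\label{ss:sard}

Fix the following data over $\kk$: a smooth projective variety $W$, a rational map $\tau\colon W\dashrightarrow V$, a foliation $\cG$ of rank $d\ge1$ killed by $d\tau$, and a vector $u\in V$. Choose a birational model $W'\to W$ on which $\cN=\cG^\perp\subset\Omega_W$ is a subbundle. Choose a very ample divisor $H$ on $W'$ such that $\cN(H)$ is generated by sections $\omega_i$, and a basis $e_0=1,e_1,\dots$ of $H^0(H)$. We regard these as rational forms and functions.

\begin{proposition}\label{prop:sard}
The following holds for all $t$ outside a null set that depends only on these data. Suppose that $Y_t$ is not hyperbolic, and that $\kk(W)$ is embedded in $\MM$ so that $\tau=t$ and $D$ is tangent to $\cG$. Then there is $\sigma\in T_W\otimes\MM$ with $d\tau(\sigma)=u$, whose coordinates are differentially algebraic over $\kk(W)$, such that
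\[
|\omega_i(\sigma)|\le e^{C\lambda}\max\nolimits_j|e_j|\quad\text{off small discs.}
\]
\end{proposition}

The proof follows the idea of Yomdin's quantitative Sard theorem \cite{YC}. Given a large integer $\kappa$, call a real semialgebraic set or function \emph{tame} if it is defined by $\kappa^{O(1)}$ polynomials of degree $\kappa^{O(1)}$ in a bounded number of variables. By cylindrical decomposition \cite{BPR}, tameness is preserved by quantifier elimination and by semialgebraic choice.

A tame real function $\psi$ on a subset of a fixed ball has $\kappa^{O(1)}$ intervals of monotonicity on each line. Hence $\int|d\psi|\le\kappa^{O(1)}\sup|\psi|$, and
\begin{equation}\label{eq:crofton}
|d\psi|\le\kappa^{O(1)}\sup|\psi|\quad\text{outside a set of measure }\kappa^{-3}.
\end{equation}

\begin{proof}
Choose an affine open set $U\subset W$ over which $W'\to W$ is an isomorphism and $\tau,\omega_i,e_j$ are regular. Embed it as a closed subset of $\CC^M$ with coordinates $w_1,\dots,w_M$, and put $y=(w_1,\dots,w_d)$. We may assume that $\cG$ is spanned by polynomial vector fields $\partial_1,\dots,\partial_d$ with $\partial_iy_j=\delta_{ij}$. They commute on $U$. For $\xi\in T_qU$ put $\theta_q(\xi)=\xi-\sum dy_j(\xi)\,\partial_j(q)$. Set
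\[
\varrho=e^{-\kappa^2},\qquad\eta=e^{-\kappa^3},\qquad\ell=\kappa^{4d+1}.
\]

\emph{Step 1: the null set.} By a dimension count, for each $p\in U$ and $a\le M$ there is a nonzero polynomial $P(y,w)$ of degree at most $\ell$ such that $P(y,w_a)$ vanishes to order $\ell\kappa^4$ at $p$ along the leaf. Let $J(p)$ be the matrix of these linear conditions. The lowest nonzero coefficient in $\epsilon$ of the adjugate of $\epsilon+J^*J$ is a multiple of the projection onto $\ker J(p)$. So $P$ can be taken from a list of $\kappa^{O(1)}$ polynomials in $(p,\bar p,y,w)$ of degree $\kappa^{O(1)}$. Let $\mathcal Q$ consist of these polynomials and all their $w$-derivatives.

A \emph{witness} for $(p,q)\in U\times U$ is a choice, for each $a$, of $Q\in\mathcal Q$ and a point $(\tilde y,\tilde w)$ at which $Q(p;\cdot)=0$, $Q_w\ne0$, and
\[
|\tilde y-y(q)|\le\eta,\qquad|\tilde w-w_a(q)|\le\eta,\qquad|Q_{y_j}/Q_w+\partial_jw_a(q)|\le\eta .
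\]
Given $\dot p\in\CC^M$, the \emph{value} of the witness is the vector $\zeta$ with $\zeta_a=-d_pQ(\dot p)/Q_w$.

Call $\dot p$ \emph{good} for $p\in U_t=\tau^{-1}(t)$ if the following hold for all $q,q'\in U_t$ of norm at most $2e^\kappa$, and all witnesses for $(p,q)$ and $(p,q')$, with values $\zeta$ and $\zeta'$.
\begin{enumerate}
\item[(i)] There is $\xi\in T_qU$ with $d\tau(\xi)=u$, $\|\xi\|\le\kappa^{C_0}$ and $|\zeta-\theta_q(\xi)|\le\eta^{1/2}$. Here $\|\cdot\|$ is a fixed metric on the compact manifold $W$.
\item[(ii)] Put $\delta=y(q')-y(q)$. If $|q'-q|\le\varrho^{0.9}$ and $|q'-q-\sum\delta_j\partial_j(q)|\le\varrho^{1.8}$, then
\[
\textstyle|\zeta'-\zeta-\sum\delta_j\,(d\partial_j)_q\zeta|\le\varrho^{1.5}.
\]
\end{enumerate}

We claim that, for suitable $C_0$ and large $\kappa$, the $t$ in a fixed ball for which some $p\in U_t$ has no good vector form a set of measure at most $\kappa^{-2}$. This set is tame, with complexity independent of $C_0$. On it choose a tame function $p(t)$ having no good vector. Let a dot denote the real derivative in the direction $u$. Choose tame $q(t)$, $q'(t)$ and witnesses that violate (i) or (ii) for $\dot p(t)$.

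If the measure exceeds $\kappa^{-2}$, there is a point near which all choices are smooth and the $Q$ are constant, and at which \eqref{eq:crofton} holds for each function used below. Put $\xi=\dot q$ and $\xi'=\dot q'$. A real algebraic embedding of $W$ in a Euclidean space gives $\|\xi\|\le\kappa^{O(1)}$, and this fixes $C_0$. The derivatives of $\tilde y-y(q)$ and $\tilde w-w_a(q)$ are at most $\kappa^{O(1)}\eta$. Differentiating $Q(p;\tilde y,\tilde w)=0$ therefore gives $\zeta=\theta_q(\xi)+O(e^{C\kappa}\eta)$, and likewise for $\zeta'$. So (i) holds.

In the situation of (ii), apply \eqref{eq:crofton} to the two differences in its hypothesis. Since $(d\partial_i)\partial_j=(d\partial_j)\partial_i$ on $U$, we get
\[
\textstyle\theta_{q'}(\xi')-\theta_q(\xi)=\sum\delta_j\,(d\partial_j)_q\theta_q(\xi)+O(e^{C\kappa}\varrho^{1.8}).
\]
So (ii) holds as well. This contradiction proves the claim.

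By the Borel--Cantelli lemma, for almost every $t$ and all large $\kappa$, every $p\in U_t$ has a good vector. Fix such a $t$. By transfer, the same is true for infinite $\kappa$.

\emph{Step 2: witnesses along the curve.} Let $g\in\cA^M$ lift the coordinates of the given point of $U(\MM)$. The equations of $U_t$ evaluated on $g$, and the entries of $g'-\sum y_j(g)'\partial_j(g)$, are negligible. Choose a small outer $r$ and an integer $\kappa\le e^\lambda$ such that $T(r)\prec\kappa\prec v(\varepsilon)$ for each of these errors $\varepsilon$. Call a number \emph{tiny} if it is at most $e^{-\kappa^a}$ for all $a$.

On $\DD_{8r}$ write $g=g_1/g_0$, with $g_0$ scalar, $|g_i|\le1$ and $v(g_0)=O(T(8r))$. Put
\[
Z=\{z\in\DD_{2r}:\ |g_0(z)|\ge e^{-\kappa}\}.
\]
On $Z$ the errors are tiny by \eqref{eq:PJ}. By \L ojasiewicz's inequality there are points $q(z)\in U_t$ with $|q(z)-g(z)|$ tiny. Choose $z_0$ on the unit circle with $|g_0(z_0)|\ge e^{-v(g_0)}$, and put $p=q(z_0)$. We show that $(p,q)$ has a witness for every $q=q(z)$.

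Fix $a$. Take $P$ for $p$ and $a$ from the list, scaled so that its largest coefficient has modulus $1$. For $|\beta|\le6\ell$, the polynomial $P_\beta=\partial^\beta(P(y,w_a))$ has degree $O(\ell)$. The function $g_0^{C\ell}P_\beta(g)$ is holomorphic and bounded by $e^{\kappa\ell}$ on $\DD_{8r}$. By Gronwall's inequality, on a disc of radius $e^{-C\kappa}$ around $z_0$, the map $g$ is at tiny distance from a curve through $p$ in the leaf. So the Taylor coefficients of $g_0^{C\ell}P_\beta(g)$ at $z_0$ of order less than $\ell\kappa^4/2$ are tiny. The Schwarz lemma gives
\[
|P_\beta(q)|\le e^{-\ell\kappa^4/3}\qquad(|\beta|\le6\ell).
\]

The leaf through $q$ is a graph $w=w^q(y)$ over a polydisc of radius $e^{-C\kappa}$. Let $B$ be the concentric polydisc of radius $\eta^2$. Taylor's formula gives $|P(y,w_a^q(y))|\le\eta^{10\ell}$ on $B$. By the Remez inequality, on at least half of $B$ some coefficient of $P(y,\cdot)$ has modulus at least $\eta^{4\ell}$. For such $y$, factoring $P(y,\cdot)$ shows that it has a root within $\eta^4$ of $w_a^q(y)$. This root is within $e^{C\kappa}\eta^4$ of the linear Taylor polynomial of $w_a^q$.

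Choose a root with the latter property tamely. Apply \eqref{eq:crofton}, rescaled to $B$, to its difference from the linear polynomial. We find a point $\tilde y$ near which the root is holomorphic, of constant multiplicity $m$, and at which its differential is within $\eta$ of $(\partial_jw_a(q))_j$. Then $Q=\partial_w^{m-1}P$ provides the witness.

\emph{Step 3: gluing.} Fix a good vector for $p$, and let $\zeta(z)$ be the value of a measurably chosen witness for $(p,q(z))$. Put $\Psi=\sum y_j(g)'(d\partial_j)_g$. By (i) and (ii), there is a constant $C_1$ such that, for $z,z'\in Z$ with $|z'-z|\le\varrho$,
\[
|\zeta|\le\kappa^C(1+|g|)^{C_1},\qquad\zeta(z')=\zeta(z)+(z'-z)\Psi(z)\zeta(z)+O(\varrho^{1.5}).
\]
Mollify $\zeta$ at scale $\varrho$. Where $|g_0|\ge2e^{-\kappa}$, the result $\zeta_1$ satisfies
\[
|\zeta_1-\zeta|+|\bar\partial\zeta_1|+|\partial\zeta_1-\Psi\zeta|=O(\varrho^{1/3}).
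\]
Let $\chi$ be a fixed smooth cutoff in the variable $e^\kappa|g_0|$, equal to $0$ below $3$ and to $1$ above $4$. Then $\bar\partial(\chi g_0^{C_1+2}\zeta_1)=O(\kappa^Ce^{-\kappa})$. The Cauchy transform gives a holomorphic $S$ on $\DD_{3r/2}$ within $e^{-\kappa/2}$ of $\chi g_0^{C_1+2}\zeta$. Put $\sigma=S/g_0^{C_1+2}$.

The poles of $\sigma$ are bounded by a multiple of those of $g$, and
\[
|\sigma|\le\kappa^C(1+|g|)^{C_1}+e^{-\kappa/2}|g_0|^{-C_1-2}.
\]
The last term contributes $O(1)$ to the characteristic, since $\log|g_0|$ has mean square $T(r)^{O(1)}$ on circles. Hence $\sigma\in\cA^M$.

Off small discs we have $|g_0|\ge e^{-\sqrt\kappa}$, and so $\sigma=\zeta_1+O(e^{-\kappa/3})$. By (i), the class of $\sigma$ in $\MM^M$ is tangent to $U$ and satisfies $d\tau(\sigma)=u$. The required bound follows from
\[
|\omega_i(\theta_q\xi)|=|\omega_i(\xi)|\le C\|\xi\|\max\nolimits_j|e_j(q)|.
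\]
Finally, averaging $\partial(\sigma-\zeta_1)$ against a bump function of radius $e^{-\kappa/6}$ shows that $\sigma'-\Psi\sigma$ is negligible. So the coordinates of $\sigma$ are differentially algebraic over $\kk(W)$.
\end{proof}

\subsection{Forms of positive slope}\label{ss:jets}

A derivation $D$ acts on $\Omega_F$ by Lie derivative. A form $\omega$ is \emph{torsion} if the $D^i\omega$ span a finite-dimensional space.

\begin{proposition}\label{prop:torsion}
Let $F$ have a degree function and a derivation $D$ satisfying Lemma~\ref{lem:degree}(2). Let $K_0\subset F$ be a finitely generated field containing an element $z$ of height zero with $Dz=1$. Suppose that $F$ is differentially algebraic over $K_0$, and that $\Omega_{K_0}\subset\Omega^{>-\epsilon}$ for every $\epsilon>0$. Then every element of $\Omega^{>0}$ is torsion.
\end{proposition}

We use Demailly's estimate \cite[Theorem 2.37 and Corollary 2.38]{De11}. Let $W$ be smooth and projective of dimension $w$, and let $A$ be an ample $\mathbb Q$-divisor. Let $E_{k,m}$ be the bundle of Green--Griffiths jet differentials of order $k$ and weight $m$. Put $H_k=\sum_{j\le k}1/j$ and $l=mH_k/(kw)$. Then
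\begin{equation}\label{eq:Dem}
h^0\big(E_{k,m}\otimes\cO(l(A-K_W))\big)\ge\operatorname{rk}E_{k,m}\cdot\frac{l^w}{w!}\,(A^w-o(1)),
\end{equation}
where first $m\to\infty$ through sufficiently divisible values, and then $k\to\infty$.

\begin{proof}
Let $p$ be the differential transcendence degree of $F$ over $\kk$, which is finite. Suppose that $\omega\in\Omega^{>c}$ is not torsion, with $c>0$. Put $\epsilon=c/(2p+2)$. Choose $W$ with $K_0\subset\kk(W)$, $\omega\in\Omega_W^{>c}$ and $\Omega_{K_0}\subset\Omega_W^{>-\epsilon}$.

\emph{Step 1: jets.} Let $g_1,g_2,\dots$ be finitely many generators of $\kk(W)$, and order the $D^jg_i$ lexicographically in $(j,i)$. If $D^jg_i$ is algebraic over the preceding elements, then $D^{j+1}g_i$ is affine linear in the $D^{j+1}g_{i'}$ with $i'<i$, with coefficients of order at most $j$. So the set of such $i$ stabilizes. After adjoining finitely many derivatives to $K=\kk(W)$, we may therefore assume that
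\[
\textstyle D|_K=\partial_0+\sum_{i=1}^p(Dy_i)\,\partial_i,\qquad\partial_i\in\Der K,\quad y_i\in K,
\]
where the $D^jy_i$ with $j\ge1$ are algebraically independent over $K$.

Put $w=\dim W$. Take a basis $\theta_1,\dots,\theta_w$ of $\Omega_K$ whose first $s=w-p-1$ members kill all the $\partial_i$, and whose remaining members are $dy_1,\dots,dy_p,dz$. Let $J_k$ be the space of $k$-jets of curves $\gamma$ in $W$, and let $\xi_{ji}$ be the $(j-1)$-st total derivative of $\theta_i(\gamma')$. Over $K$, the $\xi_{ji}$ are coordinates on $J_k$ of weight $j$. Call them \emph{normal} if $i\le s$ and \emph{tangential} otherwise. Let $\Sigma_k$ be the zero locus of the normal coordinates.

The derivation $D$ defines a point $\gamma_k\in\Sigma_k(F)$. By the algebraic independence above, its reparametrizations with coefficients in $\kk$ are Zariski dense in the $K$-variety $\Sigma_k$.

On any model whose function field contains $z$, the map $dz$ from the line spanned by $D$ to $\cO$ is a bijective morphism. As that line has nonnegative degree, the map is an isomorphism. Thus $D$ is a regular section of the tangent bundle over a full open set. Since $J_k\subset TJ_{k-1}$, induction shows that $\gamma_k$ is a morphism from a full open set to $J_k$. The same holds with $W$ replaced by any higher model.

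We thus have bundles $\Omega_j=\gamma_j^*\Omega_{J_j}$ with $\Omega_j/\Omega_{j-1}\simeq\Omega_W$. Let $\cN_j\subset\Omega_j$ be the conormal space of $\Sigma_j$, and put $M_j=\Omega_j/\cN_j$. The rank of $M_j$ is $w+(p+1)j$.

\emph{Step 2: a lower bound.} The total derivative extends $D$ to $\bigcup\Omega_j$. For $B\subset\Omega_W$, the space $B_j=\sum_{i\le j}D^iB\subset\Omega_j$ is an iterated extension of copies of $B$. Indeed, $D^j\colon B\to B_j/B_{j-1}$ is a morphism by Step 1, applied to a model on which $B$ is a subbundle. Hence $\mu_{\min}(B_j)\ge\mu_{\min}(B)$.

Pullback gives maps $M_j\to\Omega_F$ compatible with $D$. We apply the inequality to three choices of $B$.
\begin{itemize}
\item For $B=\Omega_W$, it bounds the slopes of $M_j$ from below, independently of $j$.
\item For $B=\Omega_W^{>c}$, it shows that at least $j$ slopes of $M_j$ exceed $c$, because $\omega$ is not torsion.
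\item For $B=\Omega_W^{>-\epsilon}$, it shows that at least $(p+1)j$ slopes exceed $-\epsilon$. Indeed, a differential transcendence basis in $K_0$ gives $pj$ elements that are independent in $\Omega_F$. The $D^idz$ with $1\le i\le j$ are independent in $M_j$ and vanish in $\Omega_F$.
\end{itemize}
So $\deg M_j\ge cj/2-O(1)$. Summation by parts gives
\begin{equation}\label{eq:lower}
\frac1{H_k}\sum_{j=1}^k\frac{\deg M_j-\deg M_{j-1}}j\ge\frac c2-o(1).
\end{equation}

\emph{Step 3: leading monomials.} Order the variables $\xi_{ji}$ lexicographically in $(j,i)$. To define the \emph{leading monomial} of a polynomial, take the terms of least normal degree, then those with lexicographically largest normal part, and then the one with lexicographically largest tangential part. A triangular change of the frame $(\theta_i)$ preserves the leading monomial.

Outside codimension two, $(\theta_i)$ defines a flag of subbundles of $\Omega_W$. Let $L_1,\dots,L_w$ be the divisor classes of its graded pieces, so that $\sum L_i=K_W$. Fix an ample $\mathbb Q$-divisor $A$ with $\deg A<c/4$. If a section in \eqref{eq:Dem} has leading monomial $\xi^\nu$, then its leading coefficient is a section of
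\begin{equation}\label{eq:class}
\textstyle l\big(A+\sum_i(Z_i-1)L_i\big),\qquad\text{where } Z_i=\sum_jZ_{ji},\quad Z_{ji}=\nu_{ji}/l .
\end{equation}

Give the monomials of weight $m$ the uniform probability. As $m\to\infty$, the vector $(j\nu_{ji}/m)$ equidistributes in the simplex. In the limit, the variables $jH_kZ_{ji}$ have mean $1$, have $a$-th moment at most $a!$, and are negatively correlated. So $Z_i$ has mean $1$, variance $O(H_k^{-2})$ and bounded moments.

When all $Z_i=1+o(1)$, the class \eqref{eq:class} has at most $l^w(A^w+o(1))/w!$ independent sections. In general it has $O(l^w(1+\sum Z_i)^w)$. Comparing with \eqref{eq:Dem}, we see that a monomial is the leading monomial of a global section with probability $1-o(1)$.

\emph{Step 4: an upper bound.} The forms $d\xi_{ji}$ with $i\le s$ define a flag in $\cN_k$, with graded line bundles $N_{ji}$. We have
\[
\textstyle\sum_{i\le s}\deg N_{ji}=\deg K_W-(\deg M_j-\deg M_{j-1}).
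\]
Let $a_i$ be the degree of the $i$-th graded piece of the flag $(\theta_i)$, taken as a flag of subbundles on a higher model. Then $N_{ji}$ maps bijectively to that piece, so $\delta_{ji}=a_i-\deg N_{ji}\ge0$.

Let $P$ be a global section with leading monomial $\xi^\nu$ of normal degree $d$. Replace $\gamma_k$ by a general reparametrization. This is induced by an automorphism of $J_k$ that preserves $\Sigma_k$ and the flag in its conormal bundle, so it changes none of the degrees. By density, the coefficient in $P$ of the normal part of $\xi^\nu$ does not vanish at $\gamma_k$. The order $d$ term of $P$ at $\gamma_k$ is a section of $\operatorname{Sym}^d\cN_k\otimes\cO(l(A-K_W))$. Its leading coefficient is a nonzero section of $\bigotimes_{i\le s}N_{ji}^{\nu_{ji}}\otimes\cO(l(A-K_W))$. Therefore
\[
G:=\sum_{j}\sum_{i\le s}\delta_{ji}Z_{ji}\le\deg A-\deg K_W+\sum_{i\le s}a_iZ_i .
\]

Put $b=\deg A-\deg K_W+\sum_{i\le s}a_i$. By Step 3, $G\le b+o(1)$ with probability $1-o(1)$. Since $\delta_{ji}\ge0$, we have $\mathbb E(G^2)\le3(\mathbb EG)^2$. The Cauchy--Schwarz inequality then gives $\mathbb EG\le b+o(1)$. On the other hand, \eqref{eq:lower} gives $\mathbb EG\ge b-\deg A+c/2-o(1)$. This is a contradiction.
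\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
First, the geometric generic hyperplane section contains no rational curve. Such a curve would be parametrized by $\PP^1_K$, with $K$ finite over $\kk(t)$. Take $F=K(z)$, with the degree along $\PP^1_K$ and $D=d/dz$. All derivations of $K$ extend to elements of $\fg^0$, so we would have a moving point.

Now let $t$ have algebraically independent coordinates over $\kk$, and let it avoid the countably many null sets of Proposition~\ref{prop:sard}. Suppose that $Y_t$ is not hyperbolic. Start with the differential field generated by $K_0=\kk(z,t,x)$ in $\MM$. Adjoin the coordinates of $\sigma$, and their derivatives, for all data to which Proposition~\ref{prop:sard} applies, and repeat. The union $F$ is countable and differentially algebraic over $K_0$. Give it the degree function of Lemma~\ref{lem:degree}. It remains to verify Definition~\ref{def:moving}(3).

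For $\epsilon>0$, the algebra $\fg^\epsilon$ kills $z$ and $t$, which have height zero. It also kills $\kk(x)$. Otherwise Lemma~\ref{lem:Lie} and Proposition~\ref{prop:rational}, with $\kk(t)\subset\kk(W_0)$, would give a rational curve in a generic hyperplane section. So $\Omega_{K_0}\subset\Omega^{>-\epsilon}$, and $\Omega^{>0}$ is torsion by Proposition~\ref{prop:torsion}.

Fix a model $W_0$ with $K_0\subset\kk(W_0)$. Let $F_1\supset\kk(W_0)$ be a finitely generated differential subfield of $F$ over which $\Omega_{W_0}^{>0}$ is defined. The module $\Omega_{F_1}$ is finitely generated over the principal ideal domain $F_1[D]$. So its torsion submodule $\Theta$ is finite-dimensional and $\Omega_{F_1}/\Theta$ is free.

The space $\Theta$ is integrable, a fact known from control theory \cite{AMP}. Indeed, $d$ induces a linear map $\Theta\to\bigwedge^2(\Omega_{F_1}/\Theta)$ commuting with $D$. The target has no torsion, since $D$ raises the total order of every nonzero element. Hence the map is zero. As $\Theta$ is stable under $D$, the space $\Theta^\perp+F_1D$ is closed under brackets too.

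It follows that $\cN=\Theta\cap D^\perp$ is the conormal space of a foliation on some model $W\ge W_0$. The derivation $D$ is tangent to this foliation, and $\cN$ contains $\Omega_{W_0}^{>0}$ and the $dt_i$.

For each basis vector $u$ of $V$, the vector $\sigma$ of Proposition~\ref{prop:sard} is defined over $F$. By Lemma~\ref{lem:degree}(3), the tuple $(\omega_i(\sigma))$ has height at most $\deg H$. So the rank one quotient of $\cN$ defined by $\sigma$ has degree at most zero, and $\sigma$ kills $\Omega_{W_0}^{>0}$. Since $\sigma t=u$, no nonzero combination of the $dt_i$ lies in $\Omega_{W_0}^{>0}$. This holds for all $W_0$, which is condition (3). We have found a moving point, contrary to the hypothesis.
\end{proof}

\section{The hyperbolicity of adjoint linear systems}\label{sec:adjoint}

We now rule out moving points under the hypotheses of the three theorems. Throughout, $(F,x,t,D)$ is a moving point and $\fg=\fg^0$. We define $\fk$, $F_0$ and $q$ as in Proposition~\ref{prop:rational}. We regard $V$ as a trivial bundle and $x$ as the line $E^{-1}\subset V^\vee$.

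The first lemma is the variational argument of Clemens, Ein and Voisin, in the scroll form of \cite{CR}; compare \cite[\S2.1]{GHX1}.

\begin{lemma}\label{lem:Lambda}
There is a subbundle $\Lambda\subset V^\vee$ containing $x$, of rank $r\le n-1$ and degree at least $-q$.
\end{lemma}

\begin{proof}
Let $K=\fk t\subset V$ and $\Lambda=K^\perp$. Differentiating $t(x)=0$ along $\fk$ gives $x\subset\Lambda$. The space $\fg/\fk$ has dimension at most $n$. It surjects onto $V/K$, and the nonzero class of $D$ lies in the kernel. So $r\le n-1$.

Let $W$ be one of the models in the definition of $q$, so that $\fg_W=\fg/\fk$. Let $\cE$ be the image of $\fg$ in $T_W\oplus V$. It has nonnegative slopes by Lemma~\ref{lem:Lie}. Let $S$ be the kernel of $\cE\to V$. The bijective morphism $\cE/S\to V$ has a source of nonnegative degree, so it is an isomorphism. Hence $\deg S\ge0$, and we get a bijective morphism $V/K\to\fg_W/S$. Therefore $\deg\fg_W\ge\deg(V/K)=-\deg\Lambda$.
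\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
By Theorem~\ref{thm:criterion}, it suffices to derive a contradiction from a moving point.

Suppose first that $q=0$, so that $\deg\Lambda=0$. By hypothesis (1), $X$ meets $\PP(\Lambda)$ in a finite set. Thus $x$ is algebraic over $\kk(\Lambda)$, and $\det\Lambda^\vee$ is big on a model of $\kk(\Lambda,x)$. This forces $\deg E=0$, a contradiction.

Suppose now that $q>0$. Let $b_1\ge\dots\ge b_N\ge0$ be the slopes of $V^\vee/x$, with multiplicity. Their sum is $\deg E$. Since $\deg(\Lambda/x)\ge\deg E-q$, we have $\sum_{i\ge r}b_i\le q$. Let $p\le r$ be the largest index such that $p=1$ or $b_{p-1}>b_p+q$. Let $P\subset V^\vee$ be the subbundle of rank $p$ such that $P/x$ is the corresponding Harder--Narasimhan piece. For $p\le i<r$ we have $b_i\le(r-i+1)q$. So $H=\det P^\vee$ satisfies
\[
\deg H=\sum_{i\ge p}b_i\le\frac{r(r+1)}2\,q .
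\]

We claim that $P$ is defined over $F_0$. This is clear if $p=1$. Otherwise choose a model $W$ in the definition of $q$ with $\deg\fg_W<b_{p-1}-b_p$. Choose a model $W'\ge W$ of $F$ on which $P$ is a subbundle. The bundle $\fk_{W'}$ is the kernel of $\fg_{W'}\to\fg_W$, and $\fg_{W'}$ has nonnegative slopes. So every quotient of $\fk_{W'}$ has degree at least $-\deg\fg_W$. By Lemma~\ref{lem:HN}, the second fundamental form
\[
\fk_{W'}\otimes(P/x)\longrightarrow V^\vee/P
\]
vanishes. Thus $P$ is stable under $\fk$, which proves the claim.

So $H$ is a nef divisor on a model of $F_0$. Apply Proposition~\ref{prop:rational} and \eqref{eq:MM} with $\tau$ slightly less than $2/(r(r+1))$. We get a rational curve $R$, not contracted in $X$, with $H\cdot R\le nr(r+1)\le n^2(n-1)$. On its normalization $P^\vee$ is globally generated, and $V\to H^0(E)$ factors through $H^0(P^\vee)$. The latter space has dimension
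\[
p+H\cdot R\le(n-1)(n^2+1).
\]
The image of $R$ therefore spans a projective space of dimension less than $(n-1)(n^2+1)$, contrary to (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ample}]
By Angehrn and Siu \cite{AS}, any $\ell$ distinct points impose independent conditions on $|K_X+mL|$ when $m\ge(n^2+2\ell n-n+2)/2$. For $\ell=(n-1)(n^2+1)+1$ and $n\geq 2$, this bound is at most $n^4$. So $|K_X+mL|$ defines an injective morphism, and every curve in its image spans a linear space of dimension at least $\ell-1$. Theorem~\ref{thm:span} applies to the image. Hence almost every member contains no nonconstant entire curve.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:va}]
Embed $X$ by $E=K_X+mL$ and suppose that it has a moving point. Write $M_E=(V^\vee/x)^\vee$ and $M_L$ for the kernel bundles of $E$ and $L$. Kodaira vanishing gives $H^i(E-(i+1)L)=0$ for $i>0$. For any point $y\in X$, the Koszul complex of $H^0(L\otimes\mathfrak m_y)$ then shows that
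\[
H^0(E-L)\otimes H^0(L\otimes\mathfrak m_y)\longrightarrow H^0(E\otimes\mathfrak m_y)
\]
is surjective. Since $M_L\otimes L$ is globally generated, so is $M_E\otimes L$. Thus $\mu_{\max}(V^\vee/x)\le\deg L$, and Lemma~\ref{lem:Lambda} gives
\[
\deg E\le q+(n-2)\deg L .
\]

If a smooth projective variety $\Phi$ maps generically finitely to a subvariety of $X$, then $K_\Phi+(n+1)L$ is pseudoeffective, by Kawamata--Viehweg vanishing and Riemann--Roch. Proposition~\ref{prop:rational} therefore gives $q\le(n+1)\deg L$. Hence $\deg E\le(2n-1)\deg L$. But $K_X+(n+1)L$ is nef, so $\deg E\ge2n\deg L$. Together these contradict $\deg E>0$. We conclude by Theorem~\ref{thm:criterion}.
\end{proof}

\section{Examples and questions}

We end with some special cases, and with the problems that our method leaves open.

\begin{example}
Ample divisors on smooth projective toric varieties and on rational homogeneous spaces are very ample. For these varieties, Theorem~\ref{thm:va} gives the Kobayashi form of Conjecture~\ref{conj} with its stated bound, for almost every member. For $\PP^n$ it covers all degrees $d\ge2n$ in every dimension. The sharp degree $2n-2$ is obtained in \cite{GHX1} for large $n$.
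\end{example}

\begin{example}
If $X$ contains no rational curve, only hypothesis (1) of Theorem~\ref{thm:span} is needed. For smooth $X$, the bound in Theorem~\ref{thm:ample} then drops to $(3n^2-n+2)/2$.

Hypothesis (1) is sharp for $n\ge4$. Let $C\subset\PP^{n-2}$ be an elliptic normal curve and let $Z$ be a projective $(n-1)$-fold without rational curves. Embed $X=C\times Z$ by the Segre map, using a sufficiently ample divisor on $Z$. A hyperplane contains $C\times\{z\}$ when $z$ satisfies $n-1$ linear equations. So every hyperplane section contains an elliptic curve.
\end{example}

\subsection{Questions}

A general hypersurface of degree $2n-3$ in $\PP^n$ contains lines. So the bound in Theorem~\ref{thm:span}(2) must grow at least linearly with $n$.

\begin{question}
Does Theorem~\ref{thm:span} hold with $2n$ in place of $(n-1)(n^2+1)$? Does Theorem~\ref{thm:ample} hold for $m\ge3n+1$?
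\end{question}

By Theorem~\ref{thm:criterion}, both would follow from the algebraic statement that there is no moving point in these ranges.

\begin{question}
In Theorem~\ref{thm:ample}, do the non-hyperbolic members lie in a proper Zariski closed subset?
\end{question}

\end{document}
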